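\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ZZ}{\mathbb{Z}^2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}_7}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Newt}{Newt}

\title{Complexity of convex shapes and periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B51 (primary), 68R15, 37B10}
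\keywords{Nivat's Conjecture, pattern complexity, annihilators, periodicity}

\begin{document}

\begin{abstract}
Nivat conjectured that a coloring of $\ZZ$ with at most $nk$ patterns on some $n\times k$ rectangle is periodic. Cyr and Kra proved this for $k=3$, and Colle and Garibaldi for $k=4$. We prove the conjecture for all rectangles and all convex shapes, with the optimal dependence on the alphabet: an aperiodic coloring with $r$ colors has at least $|\S|+r-1$ patterns on every finite convex set $\S$. For arbitrary shapes of a given size, the optimal bound is $\lceil 2\sqrt{|\S|}\,\rceil+r-2$. We also construct aperiodic subshifts of finite type defined by $O(\sqrt{|\S|})$ allowed patterns on nonconvex shapes $\S$, which disproves a conjecture of Kari and Moutot.
\end{abstract}

\maketitle

\section{Nivat's Conjecture for convex shapes}

\subsection{Background and statement of the theorem}
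Morse and Hedlund~\cite{MH} showed that an aperiodic bi-infinite sequence with $r$ distinct letters contains at least $n+r-1$ words of length $n$. We establish the same inequality in the plane.

Let $\A$ be a finite alphabet. A configuration $\eta\colon\ZZ\to\A$ is \emph{periodic} if it is invariant under translation by some nonzero vector, and \emph{aperiodic} otherwise. For finite $\S\subset\ZZ$, the \emph{$\S$-patterns} of $\eta$ are the maps $\S\to\A$ of the form $s\mapsto\eta(z+s)$ with $z\in\ZZ$. Their number is denoted by $P_\eta(\S)$, or by $P_\eta(n,k)$ when $\S$ is an $n\times k$ rectangle. The set $\S$ is \emph{convex} if $\S=\conv(\S)\cap\ZZ$.

Nivat~\cite{Niv} conjectured that $\eta$ is periodic whenever $P_\eta(n,k)\leq nk$ for some $n$ and $k$. The corresponding conjecture for convex sets goes back to Sander and Tijdeman~\cite{ST1} and Cassaigne~\cite{Cas}. Nivat's Conjecture was proved for $k\leq2$ by Sander and Tijdeman~\cite{ST2}, for $k=3$ by Cyr and Kra~\cite{CK2}, and recently for $k=4$ by Colle and Garibaldi~\cite{CG2}. For general rectangles, following~\cite{EKM,QZ}, periodicity was deduced from $P_\eta(n,k)\leq nk/2$ in~\cite{CK1}, and from $P_\eta(n,k)\leq nk/2+|\A|-1$ in~\cite{CG1} when every letter occurs. The conjecture is also known when the hypothesis holds for infinitely many rectangles~\cite{KS}, for sums of two periodic configurations~\cite{Sz}, and for uniformly recurrent configurations~\cite{KM}.

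Our main result has no restriction on the height or on the configuration:

\begin{theorem}\label{th:main}
Let $\eta\colon\ZZ\to\A$ be aperiodic, and assume that every letter of $\A$ occurs in $\eta$. Then for every nonempty, finite, convex set $\S\subset\ZZ$,
\[
P_\eta(\S)\geq|\S|+|\A|-1.
\]
\end{theorem}

The bound is attained for every $\S$ and every alphabet size $r\geq2$. Indeed, color $(x,y)$ by the residue of $x$ modulo $r-1$, and then give the origin a new color. There are $|\S|$ patterns containing the new color and $r-1$ others.

An aperiodic configuration has at least two letters, and so we obtain both conjectures:

\begin{corollary}\label{cor:nivat}
If $P_\eta(\S)\leq|\S|$ for some finite convex $\S\subset\ZZ$, then $\eta$ is periodic. In particular, $\eta$ is periodic if $P_\eta(n,k)\leq nk$ for some $n,k\geq1$.
\end{corollary}

\subsection{General shapes}
Examples of Cassaigne~\cite{Cas} show that Corollary~\ref{cor:nivat} fails without convexity. We determine the bound that holds for all shapes.

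\begin{theorem}\label{th:general}
For $\eta$ as in Theorem~\ref{th:main} and every nonempty finite $\S\subset\ZZ$,
\[
P_\eta(\S)\geq\bigl\lceil2\sqrt{|\S|}\,\bigr\rceil+|\A|-2.
\]
For all values of $|\S|\geq1$ and $|\A|\geq2$, equality holds for some $\S$ and $\eta$.
\end{theorem}

One could instead keep the hypothesis $P_\eta(\S)\leq|\S|$ and weaken the conclusion. It is known that the orbit closure of $\eta$ need not contain a periodic configuration, even if $\S-\S$ generates $\ZZ$ (Khetan~\cite{Kh}). Kari and Moutot~\cite{KM} conjectured that there is nevertheless a periodic configuration all of whose $\S$-patterns occur in $\eta$. This is false, already at the order of magnitude in Theorem~\ref{th:general}:

\begin{theorem}\label{th:sft}
There exist a configuration $\eta$, a constant $C$, and arbitrarily large finite sets $\S\subset\ZZ$ such that $P_\eta(\S)\leq C\sqrt{|\S|}$ and every configuration whose $\S$-patterns all occur in $\eta$ is aperiodic.
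\end{theorem}

\subsection{Translation to algebra}
Let $\F$ be the space of functions $\ZZ\to\C$ with finite range, and set $(T^uw)(z):=w(z+u)$. This makes $\F$ a module over the ring $\RR$ of finite sums $f=\sum_u f_uT^u$ with $f_u\in\C$. The ring $\RR$ is a Laurent polynomial ring in two variables, and so is a unique factorization domain. We write $fw$ for the module action and $w\cdot w'$ for the pointwise product.

A function $w\in\F$ is \emph{torsion} if $fw=0$ for some nonzero $f\in\RR$. The torsion functions form a submodule $\T$. The functions with two linearly independent periods form a submodule $\Per\subset\T$, and each of them has a nonzero period in every rational direction.

For finite $\S\subset\ZZ$, let $L(\S)$ be the span of $\{T^s\colon s\in\S\}$. The Newton polygon $\Newt(f)$ of a nonzero $f\in\RR$ is the convex hull of its support. We use the standard identity
\begin{equation}\label{eq:newt}
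\Newt(ff')=\Newt(f)+\Newt(f').
\end{equation}

Let $W(\S)\subset\F$ consist of the functions whose value at $z$ depends only on the pattern $s\mapsto\eta(z+s)$, $s\in\S$. The indicator functions of the patterns form a basis, and so
\[
\dim W(\S)=P_\eta(\S).
\]
The space $W(\S)$ is closed under pointwise products, it increases with $\S$, and $T^uW(\S)=W(\S+u)$. Set $V:=W(\{0\})$. The span $L(\S)V$ of the functions $fv$, with $f\in L(\S)$ and $v\in V$, is contained in $W(\S)$. We call its elements \emph{linear functions}.

We need one result from the literature (see also~\cite[Theorem 2]{Kari}).

\begin{theorem}[Kari and Szabados~\cite{KS}]\label{th:KS}
If $v\in\T$ is integer valued, then there exist nonzero, pairwise nonparallel vectors $h_1,\dots,h_k\in\ZZ$ such that $(T^{h_1}-1)\cdots(T^{h_k}-1)v=0$.
\end{theorem}

\subsection{The method and its sources}
If some element of $V$ is not torsion, the linear functions alone give Theorem~\ref{th:main}. Otherwise they fall short by at most the number of integer translates of a certain polygon $Z$ that fit inside $\conv(\S)$. We construct a product of two linear functions that belongs to $W(Z\cap\ZZ)$ and is not torsion. Its translates make up the deficit.

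Bounding complexity by counting linear functions is an idea of Kari and Szabados~\cite{KS}. The estimates in Section~\ref{sec:linear} are in the spirit of the linear version of Kneser's theorem~\cite{HLX}. The proof of Theorem~\ref{th:sft} combines Cassaigne's interleaving of periodic configurations with a variant of the $p$-adic Sudoku puzzles of Greenfeld and Tao~\cite{GT}.

The author also recalls unrefereed manuscripts from 2026 announcing proofs of Nivat's Conjecture and of its convex form, but cannot supply references or vouch for them. As recalled, the convex problem is reduced there to special ``star'' configurations, for which linear functions are supplemented by translates of a quadratic one. We use that way of dividing the count and do not claim it as new. If those announcements are correct, they have priority for Corollary~\ref{cor:nivat}. No result from them is assumed here. To the author's knowledge, the direct construction in Proposition~\ref{prop:product}, the optimal bound in Theorem~\ref{th:main}, and Theorems~\ref{th:general} and~\ref{th:sft} are new.

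\subsection{Conventions}
Until Section~\ref{sec:sft}, the configuration $\eta$ is aperiodic and contains every letter of $\A$, so that $\dim V=|\A|$. We fix an injection $\A\to\Z$ and let $v_0\in V$ be its composition with $\eta$. Thus $v_0$ is integer valued and aperiodic.

\section{Annihilators and products}

\subsection{Recurrences}
\begin{lemma}\label{lem:rec}
\begin{enumerate}[(i)]
\item The shifts of an aperiodic sequence $\Z\to\C$ with finite range are linearly independent.
\item Let $w\in\F$ and $u\in\ZZ\setminus\{0\}$. If $r(T^u)w\in\Per$ for some nonzero $r\in\C[t^{\pm1}]$, then a positive multiple of $u$ is a period of $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a sequence with at most $q$ values satisfies a linear recurrence of order $k$ whose first and last coefficients are nonzero. Any $k$ consecutive terms determine the sequence in both directions. By the pigeonhole principle, it has a period at most $q^k$. This proves (i).

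For (ii), after multiplying $r$ by a suitable $t^M-1$ we may assume that $r(T^u)w=0$. The sequences $j\mapsto w(z+ju)$ then satisfy the same recurrence. Their periods are uniformly bounded, and so they have a common period.
\end{proof}

By a \emph{binomial with direction $u$} we mean an element $p=T^u-\zeta$, where $u\in\ZZ$ is primitive and $\zeta$ is a root of unity. Complete $u$ to a basis $u,u'$ of $\ZZ$, and define a ring homomorphism
\[
\phi_p\colon\RR\to\C[t^{\pm1}],\qquad \phi_p(T^{iu+ju'}):=\zeta^it^j.
\]
Its kernel is $p\RR$, and so $p$ is prime. Two binomials are not associate if their directions are nonparallel, or if they have the same $u$ and different $\zeta$. For $N\geq1$ we have $T^{Nu}-1=\prod_{\zeta^N=1}(T^u-\zeta)$.

\subsection{The minimal polynomial}
The following is a form of the description of annihilators in~\cite{KS}. We include the short deduction from Theorem~\ref{th:KS}.

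\begin{proposition}\label{prop:g}
Suppose that $v_0\in\T$. There is a product $g=p_1\cdots p_m$ of pairwise nonassociate binomials such that:
\begin{enumerate}[(i)]
\item for $f\in\RR$, we have $fv_0\in\Per$ if and only if $g$ divides $f$;
\item $m\geq2$, and the directions of $p_1$ and $p_2$ are not parallel.
\end{enumerate}
\end{proposition}
\begin{proof}
The polynomial in Theorem~\ref{th:KS} is a product of pairwise nonassociate binomials. Let $g$ be a minimal subproduct with $gv_0\in\Per$. Then $fv_0\in\Per$ for every multiple $f$ of $g$.

Conversely, suppose that $fv_0\in\Per$ and that some factor $p=T^u-\zeta$ of $g$ does not divide $f$. Set $w:=(g/p)v_0$, so that $pw$ and $fw$ lie in $\Per$. The polynomial $r:=\phi_p(f)$ is nonzero, and $f\equiv r(T^{u'})$ modulo $p$. Hence $r(T^{u'})w\in\Per$. By Lemma~\ref{lem:rec}, $w$ has nonzero periods parallel to both $u$ and $u'$, contradicting the minimality of $g$. Thus every factor of $g$ divides $f$, and (i) follows.

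If $g=1$, or if all the directions are parallel, then $g$ is a Laurent polynomial in a single $T^u$. Lemma~\ref{lem:rec} would then make $v_0$ periodic. So (ii) holds after reordering the factors.
\end{proof}

\subsection{A product that is not torsion}
\begin{lemma}\label{lem:tensor}
Let $h_1,h_2\in\ZZ$ be linearly independent, and let $a,b\colon\Z\to\C$ be aperiodic sequences with finite range. If $H\in\F$ and $z\in\ZZ$ satisfy
\[
H(z+ih_1+jh_2)=a(i)b(j)\qquad\text{for all }i,j\in\Z,
\]
then $H\notin\T$.
\end{lemma}
\begin{proof}
Suppose that $fH=0$ with $f\neq0$, and set $\Lambda:=\Z h_1+\Z h_2$. Each character $\chi$ of the finite group $\ZZ/\Lambda$ defines an automorphism $T^u\mapsto\chi(u)T^u$ of $\RR$. The product of the images of $f$ under these automorphisms is a nonzero multiple of $f$. It is fixed by each of them, and so is supported in $\Lambda$. Write it as $\sum_{k,l}c_{kl}T^{kh_1+lh_2}$. Since it annihilates $H$,
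\[
\sum_l\Bigl(\sum_kc_{kl}\,a(i+k)\Bigr)b(j+l)=0\qquad\text{for all }i,j\in\Z.
\]
By Lemma~\ref{lem:rec}(i) applied to $b$, every inner sum vanishes for every $i$. By the same lemma applied to $a$, every $c_{kl}$ vanishes, a contradiction.
\end{proof}

\begin{proposition}\label{prop:product}
Suppose that $v_0\in\T$, let $g$ be as in Proposition~\ref{prop:g}, and set $Z:=\Newt(g)$. Then $W(Z\cap\ZZ)$ contains a function that is not torsion.
\end{proposition}
\begin{proof}
Write $g=p_1p_2q$, where $p_i=T^{u_i}-\zeta_i$ for $i=1,2$. Let $\Pi:=[0,1]u_1+[0,1]u_2$. By~\eqref{eq:newt}, we have $Z=\Pi+\Newt(q)$.

\subsubsection*{Step 1: Isolating two directions}
Set $y_2:=p_1qv_0$. Since $p_2y_2=gv_0\in\Per$, Lemma~\ref{lem:rec} shows that $y_2$ has a period $h_2=Nu_2$ with $N\geq1$. Replacing $N$ by a multiple, assume that $\zeta_2^N=1$. Then $\Delta:=T^{h_2}-1$ is divisible by $p_2$ and not by $p_1$.

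Set $y_1:=\Delta qv_0$. Since $g$ divides $p_1\Delta q$, we have $p_1y_1\in\Per$. Thus $y_1$ has a period $h_1$ that is a positive multiple of $u_1$. Finally, $p_1$ does not divide $\Delta q$, and $p_2$ does not divide $p_1q$. By Proposition~\ref{prop:g}(i), we conclude that
\begin{equation}\label{eq:y}
T^{h_i}y_i=y_i,\qquad p_iy_i\in\Per,\qquad y_i\notin\Per\qquad(i=1,2).
\end{equation}

\subsubsection*{Step 2: Aligning the aperiodic parts}
Define
\begin{align*}
E_1&:=\{z\in\ZZ\colon\text{the sequence }j\mapsto y_1(z+jh_2)\text{ is aperiodic}\},\\
E_2&:=\{z\in\ZZ\colon\text{the sequence }i\mapsto y_2(z+ih_1)\text{ is aperiodic}\}.
\end{align*}
Up to a shift, the sequence in the definition of $E_1$ depends only on the class of $z$ modulo $\Z h_1+\Z h_2$. If $E_1$ were empty, these finitely many sequences would have a common period, and $y_1$ would lie in $\Per$. Hence $E_1\neq\emptyset$. Moreover, since $p_1y_1\in\Per$, the sequence
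\[
j\mapsto y_1(z+u_1+jh_2)-\zeta_1y_1(z+jh_2)
\]
is periodic for every $z$. Hence $E_1+u_1=E_1$. In the same way, $E_2\neq\emptyset$ and $E_2+u_2=E_2$.

Choose $z_1\in E_1$ and $z_2\in E_2$. Since $u_1$ and $u_2$ are linearly independent, we can write
\[
z_1-z_2=k_1u_1+k_2u_2+d\qquad\text{with }k_1,k_2\in\Z\text{ and }d\in\Pi\cap\ZZ.
\]
Then $z:=z_2+k_2u_2$ lies in $E_2$, and $z+d=z_1-k_1u_1$ lies in $E_1$.

\subsubsection*{Step 3: Forming the product}
Define
\[
\Phi:=(p_1qv_0)\cdot(T^dqv_0).
\]
Both $p_1q$ and $T^dq$ are supported in $\Pi+\Newt(q)=Z$, and so $\Phi\in W(Z\cap\ZZ)$. The first factor of $\Phi$ is $y_2$, which has period $h_2$. Therefore $\Delta\Phi=y_2\cdot T^dy_1$, and~\eqref{eq:y} gives
\[
(\Delta\Phi)(z+ih_1+jh_2)=y_2(z+ih_1)\,y_1(z+d+jh_2).
\]
Both sequences on the right are aperiodic by Step 2. By Lemma~\ref{lem:tensor}, $\Delta\Phi\notin\T$, and hence $\Phi\notin\T$.
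\end{proof}

\section{Counting linear functions}\label{sec:linear}

In this section $\S\subset\ZZ$ is any nonempty finite set, and $L:=L(\S)$.

\subsection{Choosing a multiplier}
For $f\in L$ and $v\in V$, define
\[
K(f,v):=\{f'\in L\colon f'v\in fV\}.
\]
This is the kernel of the linear map $L\to\F/fV$ given by $f'\mapsto f'v$. Hence, if $f$ acts injectively on $V$, then
\begin{equation}\label{eq:count}
\dim LV\geq\dim(Lv+fV)=|\S|+|\A|-\dim K(f,v).
\end{equation}
The next two lemmas let us choose $f$ so that $K(f,v)$ is small.

\begin{lemma}\label{lem:generic}
Given finitely many proper subspaces of $L$, there exists $f\in L$ that lies in none of them and acts injectively on $V$.
\end{lemma}
\begin{proof}
A monomial acts injectively on $V$. Thus some $|\A|\times|\A|$ minor of the map $f\colon V\to W(\S)$ is a nonzero polynomial in the coefficients of $f$. Multiply it by one nonzero linear form vanishing on each given subspace, and choose $f$ at which the product is nonzero.
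\end{proof}

\begin{lemma}\label{lem:denom}
Let $v\in V$, and let $\Sigma\subset\RR$ contain $1$ and be closed under multiplication. There exists $a\in\Sigma$ with the following property: for all $f\in\Sigma\cap L$ and $f'\in K(f,v)$, there exists $b\in\RR$ such that $(af'-bf)v=0$.
\end{lemma}
\begin{proof}
The set $V':=\{v'\in V\colon cv'\in\RR v\text{ for some }c\in\Sigma\}$ is a subspace of $V$. Choose such a $c$ for each element of a basis of $V'$, and let $a$ be the product of these choices. Then $aV'\subseteq\RR v$. If $f'v=fv'$ with $f\in\Sigma$ and $v'\in V$, then $v'\in V'$, and so $av'=bv$ for some $b\in\RR$. Thus $af'v=fav'=bfv$.
\end{proof}

\subsection{The two estimates}
\begin{proposition}\label{prop:free}
If $V\not\subseteq\T$, then $\dim LV\geq|\S|+|\A|-1$.
\end{proposition}
\begin{proof}
Choose $v\in V\setminus\T$, and let $a$ be given by Lemma~\ref{lem:denom} with $\Sigma=\RR\setminus\{0\}$. Monomials are units, so the elements of $L$ divisible by a given prime form a proper subspace. By Lemma~\ref{lem:generic}, there exists $f\in L$ that has support equal to $\S$, is coprime to $a$, and acts injectively on $V$.

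Let $f'\in K(f,v)$ be nonzero. Since $v$ is not torsion, $af'=bf$ for some $b\in\RR$. By coprimality, $f'=rf$ for some $r\in\RR$. Then~\eqref{eq:newt} gives $\Newt(r)+\conv(\S)\subseteq\conv(\S)$, which forces $r$ to be constant. So $\dim K(f,v)\leq1$, and we apply~\eqref{eq:count}.
\end{proof}

\begin{proposition}\label{prop:torsion}
If $v_0\in\T$ and $g$ is as in Proposition~\ref{prop:g}, then
\[
\dim LV\geq|\S|+|\A|-1-\dim(L\cap g\RR).
\]
\end{proposition}
\begin{proof}
Write $\phi_i:=\phi_{p_i}$. Let $\Sigma$ be the set of elements of $\RR$ divisible by none of $p_1,\dots,p_m$, and let $a\in\Sigma$ be given by Lemma~\ref{lem:denom} with $v=v_0$. In particular, $\phi_i(a)\neq0$ for all $i$.

Since $\phi_i$ sends monomials to nonzero multiples of monomials, $\phi_i(L)$ is spanned by $\{t^k\colon k\in J_i\}$ for some nonempty finite $J_i\subset\Z$. If $p_i$ and $p_j$ have nonparallel directions, then $\phi_i(p_j)=ct^k-\zeta_j$ with $c,k,\zeta_j\neq0$. This has a zero in $\C^\times$. Composing $\phi_i$ with evaluation at that zero gives a ring homomorphism $\chi_{ij}\colon\RR\to\C$ that vanishes at both $p_i$ and $p_j$.

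By Lemma~\ref{lem:generic}, we can choose $f\in L$, acting injectively on $V$, such that:
\begin{enumerate}[(a)]
\item for all $i$, the coefficients of $t^{\min J_i}$ and $t^{\max J_i}$ in $\phi_i(f)$ are nonzero;
\item for all $i$, the polynomial $\phi_i(f)$ vanishes at no zero of $\phi_i(a)$ in $\C^\times$;
\item $\chi_{ij}(f)\neq0$ whenever $\chi_{ij}$ is defined.
\end{enumerate}
Indeed, these conditions require the nonvanishing of finitely many linear forms on $L$, each of which is nonzero at some monomial. By (a), we have $f\in\Sigma$.

Let $f'\in K(f,v_0)$. By Lemma~\ref{lem:denom} and Proposition~\ref{prop:g}(i), there exists $b\in\RR$ such that $g$ divides $af'-bf$. Thus for every $i$,
\[
\phi_i(a)\phi_i(f')=\phi_i(b)\phi_i(f).
\]
By (b), $\phi_i(f)$ divides $\phi_i(f')$ in $\C[t^{\pm1}]$. All exponents of $\phi_i(f')$ lie in $J_i$, so by (a) the quotient is a constant $\lambda_i$. In other words, $p_i$ divides $f'-\lambda_if$.

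If $p_i$ and $p_j$ have nonparallel directions, then
\[
\lambda_i\chi_{ij}(f)=\chi_{ij}(f')=\lambda_j\chi_{ij}(f),
\]
and (c) gives $\lambda_i=\lambda_j$. In particular, $\lambda_1=\lambda_2$. No direction is parallel to those of both $p_1$ and $p_2$, and so all the $\lambda_i$ equal $\lambda_1$. Hence $g$ divides $f'-\lambda_1f$. We have shown that $K(f,v_0)\subseteq\C f+(L\cap g\RR)$, and~\eqref{eq:count} gives the result.
\end{proof}

\section{Completing the proof of the main theorem}

We return to Theorem~\ref{th:main}, keeping our conventions on $\eta$.

\begin{theorem*}
If $\S\subset\ZZ$ is nonempty, finite and convex, then $P_\eta(\S)\geq|\S|+|\A|-1$.
\end{theorem*}
\begin{proof}
If $V\not\subseteq\T$, this follows from Proposition~\ref{prop:free}. So assume that $V\subseteq\T$. Let $g$ be as in Proposition~\ref{prop:g}, let $Z:=\Newt(g)$, and define the finite (possibly empty) set
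\[
\S':=\{u\in\ZZ\colon u+Z\subseteq\conv(\S)\}.
\]
If $r\neq0$ and $gr\in L(\S)$, then $\Newt(r)+Z\subseteq\conv(\S)$ by~\eqref{eq:newt}, and so $r\in L(\S')$. Thus $\dim(L(\S)\cap g\RR)\leq|\S'|$. Since $L(\S)V\subseteq W(\S)\cap\T$, Proposition~\ref{prop:torsion} gives
\begin{equation}\label{eq:tors}
\dim\bigl(W(\S)\cap\T\bigr)\geq|\S|+|\A|-1-|\S'|.
\end{equation}

By Proposition~\ref{prop:product}, there exists $\Phi\in W(Z\cap\ZZ)\setminus\T$. For $u\in\S'$, convexity of $\S$ implies that $u+(Z\cap\ZZ)\subseteq\S$, and so $T^u\Phi\in W(\S)$. No nontrivial linear combination of translates of $\Phi$ is torsion, because $\RR$ is a domain. Therefore
\begin{equation}\label{eq:free}
\dim W(\S)-\dim\bigl(W(\S)\cap\T\bigr)\geq|\S'|.
\end{equation}
Adding~\eqref{eq:tors} and~\eqref{eq:free} completes the proof.
\end{proof}

The dependence on the alphabet yields a growth estimate for the complexity function.

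\begin{corollary}\label{cor:growth}
If $F,\S\subset\ZZ$ are nonempty and finite and $\S$ is convex, then
\[
P_\eta(F+\S)\geq P_\eta(F)+|\S|-1.
\]
\end{corollary}
\begin{proof}
Color $z$ by the $F$-pattern of $\eta$ at $z$. The resulting configuration is aperiodic, has $P_\eta(F)$ letters, and has $P_\eta(F+\S)$ patterns of shape $\S$. Apply Theorem~\ref{th:main}.
\end{proof}

The estimates of Section~\ref{sec:linear} did not use convexity, and they also give the bound for general shapes.

\begin{proof}[Proof of Theorem~\ref{th:general}]
If $V\not\subseteq\T$, the inequality follows from Proposition~\ref{prop:free}, since $|\S|+1\geq2\sqrt{|\S|}$. Otherwise, let $g=p_1\cdots p_m$ be as in Proposition~\ref{prop:g}. For $i=1,2$, the polynomial $\phi_{p_i}(T^s)$ is a nonzero multiple of a monomial $t^{j_i(s)}$. The map $s\mapsto(j_1(s),j_2(s))$ is injective, because the directions of $p_1$ and $p_2$ are not parallel. We may therefore view $\S$ as the edge set of a simple bipartite graph, in which $s$ joins $j_1(s)$ to $j_2(s)$.

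Choose a spanning tree in each component, and let $\rho_1,\dots,\rho_k\geq1$ be their numbers of edges, with sum $\rho$. A bipartite graph on $n$ vertices has at most $n^2/4$ edges. Also $(a+1)^2+(b+1)^2\leq(a+b+1)^2$ for $a,b\geq1$. Hence
\[
4|\S|\leq\sum_{i=1}^k(\rho_i+1)^2\leq(\rho+1)^2.
\]
As $s$ ranges over the edges of the trees, the vectors $(\phi_{p_1}(T^s),\phi_{p_2}(T^s))$ are linearly independent, as one sees by removing leaves one at a time. Since $\phi_{p_1}$ and $\phi_{p_2}$ vanish on $g\RR$, it follows that
\[
|\S|-\dim(L(\S)\cap g\RR)\geq\rho\geq2\sqrt{|\S|}-1.
\]
The inequality now follows from Proposition~\ref{prop:torsion}.

For equality, we use an interleaving as in~\cite{Cas}. Given $r\geq2$, define
\[
\eta(rx+i,y):=\begin{cases}\mathbf 1_{y\geq0}&\text{if }i=0,\\ \mathbf 1_{x\geq0}&\text{if }i=1,\\ i&\text{if }2\leq i<r.\end{cases}
\]
This configuration has $r$ letters. If $h$ is a period, then $rh$ is a period of each of the first two layers, and so $h=0$. On the set $\{(rx,y)\colon0\leq x<n,\ 0\leq y<k\}$ there are $n+k+r-2$ patterns. Given $M\geq1$, choose $n$ and $k$ with $|n-k|\leq1$ and $n+k=\lceil2\sqrt M\,\rceil$. Then $nk\geq M$, and any $M$-element subset of this set attains the bound.
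\end{proof}

\section{An aperiodic subshift of low complexity}\label{sec:sft}

To prove Theorem~\ref{th:sft}, we construct finitely many sequences of linear complexity whose aperiodicity is forced by a local rule. We then place them on different cosets of a sublattice. In this section, a bar denotes reduction modulo $7$.

\subsection{Admissible families}
For $\kappa\in\{0,\dots,6\}$, set $\lambda_\kappa(x,y):=x+\kappa y$ and $\kappa^*:=\infty$. Set $\lambda_\infty(x,y):=y$ and $\infty^*:=0$. For each of these eight indices, $(\lambda_\kappa,\lambda_{\kappa^*})$ is a bijection of $\ZZ$. At each nonzero point of $\FF^2$, exactly one $\lambda_\kappa$ vanishes. Define $56$ surjective linear forms $\ZZ\to\Z$ by
\[
\ell_{\kappa,j}:=\lambda_\kappa+7j\lambda_{\kappa^*}\qquad(0\leq j\leq6).
\]

\begin{definition}
A family $c$ of sequences $c_{\kappa,j}\colon\Z\to\FF^\times$ is \emph{admissible} if for every $z\in\ZZ$, the array $t_{\kappa,j}:=c_{\kappa,j}(\ell_{\kappa,j}(z))$ obeys the following rule:
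\begin{itemize}
\item[(R)] There exist $\kappa$ and $j_0\in\{0,\dots,6\}$ such that $t_{\kappa,j}=(j-j_0)\,t_{\kappa^*,0}$ for all $j\neq j_0$, while for each $\kappa'\neq\kappa$ the row $(t_{\kappa',j})_j$ is constant.
\end{itemize}
The family is \emph{normalized} if $c_{\kappa,j}(n)=\bar n$ for all $\kappa,j$ and all $n$ not divisible by $7$.
\end{definition}

Note that an array obeying (R) has exactly one nonconstant row.

\begin{lemma}\label{lem:exist}
There is a normalized admissible family in which each sequence has at most $42n$ words of length $n$, for all $n\geq1$.
\end{lemma}
\begin{proof}
For a nonzero $7$-adic integer $\xi$, let $\sigma(\xi)\in\FF^\times$ be its lowest nonzero digit. Choose $\theta=(\theta_1,\theta_2)\in(7\Z_7)^2$ with $1,\theta_1,\theta_2$ linearly independent over $\mathbb Q$, and set
\[
c_{\kappa,j}(n):=\sigma\bigl(n+\ell_{\kappa,j}(\theta)\bigr).
\]
This family is well defined and normalized.

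Given $z\in\ZZ$, write $z+\theta=7^k\omega$ with $\omega\in\Z_7^2$ and $\bar\omega\neq0$. Then $t_{\kappa,j}=\sigma(\ell_{\kappa,j}(\omega))$. Let $\kappa$ be the unique index with $\lambda_\kappa(\omega)=7m$ for some $m\in\Z_7$. The other rows are constant, and $y:=\lambda_{\kappa^*}(\omega)$ satisfies $t_{\kappa^*,0}=\bar y\neq0$. Since $\ell_{\kappa,j}(\omega)=7(m+jy)$, rule (R) holds with $j_0$ defined by $\bar m+j_0\bar y=0$.

To count words, choose $k$ with $n\leq7^k<7n$. Among $n$ consecutive arguments of $\sigma$, at most one is divisible by $7^k$. The values at the others are determined by the first argument modulo $7^k$. So there are at most $6\cdot7^k\leq42n$ words.
\end{proof}

\begin{proposition}\label{prop:renorm}
If $c$ is a normalized admissible family, then there exists $z_0\in\ZZ$ such that the family $c'_{\kappa,j}(n):=c_{\kappa,j}\bigl(7n+7\ell_{\kappa,j}(z_0)\bigr)$ is normalized and admissible.
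\end{proposition}
\begin{proof}
The array of $c'$ at $z$ is the array of $c$ at $7(z+z_0)$, so $c'$ is admissible for every $z_0$. In particular, $e_{\kappa,j}(n):=c_{\kappa,j}(7n)$ is admissible. It remains to choose $z_0$.

\subsubsection*{Step 1: The sequences with a given $\kappa$}
Fix $\kappa$. We claim that there exists $\delta_\kappa\in\FF$ such that for all $j$ and $n$,
\begin{equation}\label{eq:delta}
e_{\kappa,j}(n)=\bar n+\delta_\kappa\qquad\text{whenever }\bar n+\delta_\kappa\neq0.
\end{equation}

Call $\alpha(j)=m+jy$ a \emph{progression} if $m,y\in\Z$ and $\bar y\neq0$. Given $\alpha$, consider the array of $c$ at the point $z$ with $\lambda_\kappa(z)=7m$ and $\lambda_{\kappa^*}(z)=y$. Since $c$ is normalized, every row other than row $\kappa$ is constant, and $t_{\kappa^*,0}=\bar y$. So (R) gives $e_{\kappa,j}(\alpha(j))=(j-j_0)\bar y$ for $j\neq j_0$. Set $\delta(\alpha):=-\overline{\alpha(j_0)}$. Then for each $0\leq j\leq6$,
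\begin{equation}\label{eq:alt}
\overline{\alpha(j)}+\delta(\alpha)=0\qquad\text{or}\qquad e_{\kappa,j}(\alpha(j))=\overline{\alpha(j)}+\delta(\alpha).
\end{equation}
For all $j$ and $n$ there is a progression with $\alpha(j)=n$. It therefore suffices to show that $\delta(\alpha)$ does not depend on $\alpha$.

Suppose that $\delta:=\delta(\alpha)$ and $\delta':=\delta(\alpha')$ are distinct. The congruences $\alpha(j)\equiv\alpha'(j+1)$ and $\alpha'(j)\equiv\alpha(j+1)$ modulo $7$ cannot both hold for all $j$, since this would give $\alpha(0)\equiv\alpha(2)$. Exchanging $\alpha$ and $\alpha'$ if necessary, we may assume that the first holds for at most one $j\in\{0,\dots,5\}$. At most four values of $j$ make one of $\overline{\alpha(j)}$ and $\overline{\alpha'(j+1)}$ belong to $\{-\delta,-\delta'\}$. Hence there exists $j\in\{0,\dots,5\}$ such that, with $n:=\alpha(j)$ and $n':=\alpha'(j+1)$, the four elements $\delta,\delta',-\bar n,-\bar n'$ are distinct.

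By~\eqref{eq:alt}, we have $e_{\kappa,j}(n)=\bar n+\delta$ and $e_{\kappa,j+1}(n')=\bar n'+\delta'$. Since $\bar n\neq\bar n'$, there is a progression $\alpha''$ with $\alpha''(j)=n$ and $\alpha''(j+1)=n'$. Applying~\eqref{eq:alt} to it gives
\[
\delta(\alpha'')\in\{\delta,-\bar n\}\cap\{\delta',-\bar n'\}=\emptyset.
\]
This contradiction proves~\eqref{eq:delta}.

\subsubsection*{Step 2: A common center}
Let $H_\kappa\subset\FF^2$ be the line $\lambda_\kappa+\delta_\kappa=0$. If $\bar z\notin H_\kappa$, then by~\eqref{eq:delta}, row $\kappa$ of the array of $e$ at $z$ is constant. Since some row is nonconstant, the eight pairwise nonparallel lines $H_\kappa$ cover $\FF^2$.

Choose $z_0\in\ZZ$ such that $\bar z_0$ lies on two of these lines, and suppose that it does not lie on some $H_\kappa$. The line through $\bar z_0$ parallel to $H_\kappa$ misses $H_\kappa$ and meets each of the other seven lines once. Two of these intersection points coincide, so one of its seven points is not covered, a contradiction. Thus $\overline{\lambda_\kappa(z_0)}+\delta_\kappa=0$ for all $\kappa$. By~\eqref{eq:delta}, the family $c'_{\kappa,j}(n)=e_{\kappa,j}(n+\ell_{\kappa,j}(z_0))$ is normalized.
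\end{proof}

\begin{corollary}\label{cor:aper}
Every sequence in a normalized admissible family is aperiodic.
\end{corollary}
\begin{proof}
Otherwise, let $M\geq1$ be the least integer that is a period of some sequence in some such family. If $7\nmid M$, choose $n$ with $7\nmid n(n+M)$. The values at $n$ and $n+M$ then differ by normalization, which is impossible. So $7\mid M$, and Proposition~\ref{prop:renorm} produces a sequence of period $M/7$, contradicting minimality.
\end{proof}

\subsection{Interleaving the sequences}
\begin{proof}[Proof of Theorem~\ref{th:sft}]
Label the pairs $(\kappa,j)$ by $i=0,\dots,55$. For a normalized admissible family $c$, define
\[
\eta_c(56x+i,y):=\bigl(i,\ \bar x,\ \bar y,\ c_i(\ell_i(x,y))\bigr).
\]
A period of $\eta_c$ has the form $(56x,y)$, and then $\ell_i(x,y)$ is a period of $c_i$ for each $i$. By Corollary~\ref{cor:aper}, all the $\ell_i(x,y)$ vanish, and so $x=y=0$. Thus $\eta_c$ is aperiodic.

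Let $\eta:=\eta_c$ for the family of Lemma~\ref{lem:exist}. Let $(a_i,b_i)$ generate the kernel of $\ell_i$. Fix a finite set $Q$ that contains $(0,1)$, the points $(i,0)$ for $0\leq i\leq55$, and all the points $(56a_i,b_i)$.

Suppose that every $Q$-pattern of a configuration $\xi$ occurs in $\eta$. The first three entries of a letter of $\xi$ determine those of its horizontal and vertical neighbors, in the same way as in $\eta$. After translating $\xi$, we may therefore assume that its first three entries agree with those of $\eta$ everywhere. The fourth entry of $\xi(56x+i,y)$ is unchanged when $(a_i,b_i)$ is added to $(x,y)$. So it equals $\tilde c_i(\ell_i(x,y))$ for some sequence $\tilde c_i$. The family $\tilde c$ is normalized, because every letter of $\xi$ occurs in $\eta$. It is admissible, because (R) is a condition on the $56$ consecutive letters of a row that start with first entry $0$. Hence $\xi=\eta_{\tilde c}$ is aperiodic.

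Now set $D_N:=\{(56x,y)\colon0\leq x,y<N\}$ and $\S:=Q\cup D_N$. Since $\S\supseteq Q$, every configuration whose $\S$-patterns occur in $\eta$ is aperiodic. A translate of $D_N$ sees only one of the sequences $c_i$, and the values of $\ell_i$ on an $N\times N$ square lie in an interval of $49N$ integers. So a $D_N$-pattern of $\eta$ is determined by the first three entries at its corner and by a word of length $49N$ in $c_i$. By Lemma~\ref{lem:exist}, there is a constant $C$, independent of $N$, such that
\[
P_\eta(\S)\leq P_\eta(Q)\,P_\eta(D_N)\leq CN\leq C\sqrt{|\S|}.\qedhere
\]
\end{proof}

\section{Further directions}

Corollary~\ref{cor:nivat} has no direct analog in dimension three or more~\cite{ST1}. In the plane, there are two natural questions that we have not been able to settle.

The first concerns general shapes. In each of our aperiodic examples with $P_\eta(\S)\leq|\S|$, the configuration is periodic on every coset of some sublattice of finite index. Kari~\cite{Kari} asked whether low complexity always forces such a structure. Convexity enters our argument only in~\eqref{eq:free}, where it provides room for the translates of $\Phi$. For a general shape, a different supply of nontorsion functions would be needed.

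The second concerns growth. In dimension one, $P_\eta(n)-n$ is nondecreasing for every aperiodic sequence. We do not know whether $P_\eta(n,k)-nk$ is nondecreasing in each variable for every aperiodic configuration. This would strengthen both Corollary~\ref{cor:growth} and Theorem~\ref{th:main} in the case of rectangles.

\end{document}
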